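\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\tac}{\tau^{\mathrm{ac}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Soliton resolution for quasi-linear KdV]{Soliton resolution for nonnegative solutions of the quasi-linear $K(n+2,n)$ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for nonnegative solutions of the Rosenau--Hyman equations $K(n+2,n)$, $n>0$. Every nonnegative datum of finite mass and energy has a global weak solution, understood in mass coordinates. Under a mild decay condition, every such solution splits, as $t\to\infty$, into solitary waves with positive limiting speeds and a remainder whose energy tends to zero. The number of waves is determined by the mass alone. For $n>1$ the waves are compactons. Neither smallness nor integrability is used. The proof combines a monotonicity formula with local smoothing estimates in the mass coordinate.
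\end{abstract}

\maketitle

\section{Introduction}

We study the large time behavior of nonnegative solutions of
\begin{equation}\label{eq}
\begin{cases}
\partial_t u+\partial_x(u^{n+2})+\frac{n+1}{n}\,\partial_x^3(u^n)=0 & \text{on } \R\times(0,\infty),\\
u(0,x)=u_0(x)\ge 0 & \text{on }\R,
\end{cases}
\end{equation}
where $n>0$ is a real number. After $x$ and $t$ are multiplied by $\sqrt{n/(n+1)}$, this is the case $m=n+2$ of the equation $K(m,n)$ of Rosenau and Hyman \cite{RH},
\[
u_t+(u^m)_x+(u^n)_{xxx}=0 .
\]
For $n=1$, \eqref{eq} is the modified KdV equation. For $n\ne1$ it is quasi-linear. For $n>1$ its dispersion vanishes with $u$, and its solitary waves have compact support and are called compactons. The formally conserved mass and energy are
\[
M=\int u\,dx,\qquad E=\frac1n\int u^{n+1}\,dx .
\]

When the coefficient of the third derivative stays away from zero, quasi-linear equations of KdV type have a good short time theory. It starts with Craig--Kappeler--Strauss \cite{CKS}. Akhunov \cite{Akh} used local smoothing to remove their sign condition and to treat systems; see also \cite{Mi,AAW}. These results do not address large times.

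Much less is known when the dispersion degenerates. Ill-posedness in regular Sobolev spaces is proved for several such equations in \cite{ASWY,JO}. Zilburg--Rosenau \cite{ZR} showed that smooth, nonnegative, compactly supported solutions of $K(m,n)$, $m,n\ge2$, must lose their regularity in finite time. For related models, weak solutions are constructed in \cite{AW}, and local solutions with edges flatter than those of a compacton in \cite{GHM2}. Variational and spectral stability of compactons is studied in \cite{GHM1,HRS}.

Interest in these equations comes from the computations of \cite{RH}, in which large data break up into a train of compactons. That this happens in general is a form of the soliton resolution conjecture. For equations of KdV type, the large data proofs known to us rely on inverse scattering, as in \cite{ES}. Without integrability the theory starts close to the solitons \cite{MM}. For non-integrable models the conjecture is known for energy critical waves with symmetry \cite{DKM,JL}. On the lack of integrability of compacton equations see \cite{HEER,Hy}. Here we prove resolution for nonnegative solutions of \eqref{eq} of any size.

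The reason for the choice $m=n+2$ appears in the mass coordinate. For a smooth positive solution let $U(t,x)=\int_x^\infty u$, and let $X(t,\cdot)$ be the inverse of $U(t,\cdot)$ on $(0,M)$. Put $v=\frac{n+1}{n}u^n$, and regard $P=u^{n+1}$ as a function of $(t,\mu)$, where $\mu=U$. Then $U_t=uP+v_{xx}$, $\partial_x=-u\,\partial_\mu$ and $v_x=-P_\mu$. Hence
\begin{equation}\label{lag}
X_t=P+P_{\mu\mu},\qquad P=(-X_\mu)^{-n-1},\qquad 0<\mu<M .
\end{equation}
This change of variables is Rosenau's Lagrange map \cite{Ro}. The right side of \eqref{lag} is linear in $P$. With
\[
\psi(\mu)=1-\cos\mu,
\]
the solitary wave $\Phi_c(x-ct)$ of speed $c>0$ is given by $P=c\psi$ on $(0,2\pi)$. Explicitly,
\begin{equation}\label{wave}
\Phi_c(X_c(\mu))=(c\psi(\mu))^{\frac1{n+1}},\qquad X_c(\mu)=-\int_\pi^\mu (c\psi)^{-\frac1{n+1}},
\end{equation}
and $\Phi_c=0$ outside the range of $X_c$. This range is bounded exactly when $n>1$. Every solitary wave has mass $2\pi$.

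The starting point of the proof is the identity
\begin{equation}\label{heart}
\frac{d}{dt}\int_{\{U<2\pi k\}}(1-\cos U)\,dx=-P(t,2\pi k)\le0,\qquad 2\pi k\le M .
\end{equation}
It shows that each successive portion of mass $2\pi$, counted from the right, stays localized for all time. It also shows that $P$ is integrable in time at the points between these portions. On an interval of length $2\pi$ with zero boundary values, local smoothing has a weight for which the gain is a perfect square that vanishes only on multiples of $\psi$. This drives each portion towards a solitary wave. The remaining work is to pass from time averages to all times, and to stop the speeds from drifting.

Several ingredients have precedents. Local smoothing is due to Kato \cite{Ka} and Kruzhkov--Faminskii \cite{KF}. Trigonometric conservation laws for $K(n,n)$ appear in \cite{RH}, and for $n=1$ the integral in \eqref{heart}, without the truncation, is the sine-Gordon potential energy. The perfect square is modeled on Martel's virial identity \cite{Ma}. The function $\psi$ is Rosier's undamped mode at the critical length $2\pi$ \cite{Rosier}. We have not found \eqref{heart} in the literature.

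\subsection*{Assumptions on solutions}
As in gas dynamics with vacuum \cite{Wa}, we define weak solutions in the mass coordinate. For a nonincreasing function $X$ on $(0,M)$, let $\tau=-\partial_\mu X$. This is a nonnegative measure, and we write $\tac$ for the density of its absolutely continuous part. Set
\[
\gamma=\frac n{n+1},\qquad P=(\tac)^{-n-1},\qquad e=\frac1n(\tac)^{-n}=\frac1nP^\gamma .
\]
If $\int e\,d\mu<\infty$, then $X'\neq0$ almost everywhere, so the inverse $U$ of $X$ is absolutely continuous. The image of Lebesgue measure under $X$ then has a density $u=-U_x$, with mass $M$ and energy $\int e\,d\mu$. Conversely, every nonnegative $u\in L^1\cap L^{n+1}$ of mass $M$ arises in this way. Jumps of $X$ correspond to intervals on which $u=0$. Let $X_0$ correspond to $u_0$, and define
\[
B_\eta(P)=\int_0^M\bigl(3\eta P_\mu^2+2\eta'PP_\mu-\eta P^2\bigr)\,d\mu .
\]

A \emph{solution} of \eqref{eq} is a function $X\in C([0,\infty);L^1_{\rm loc}(0,M))$, nonincreasing in $\mu$, with $X(0)=X_0$ and the following properties. We also call the density $u(t)$ a solution.
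\begin{enumerate}
\item[(S1)] \emph{Regularity.} $P\in L^2_{\rm loc}([0,\infty);H^1_0(0,M))$. For almost every $t$, the measure $\tau(t)$ is absolutely continuous on the open set $\{P(t)>0\}$.
\item[(S2)] \emph{Equation.} $X_t=P+P_{\mu\mu}$ in the sense of distributions on $(0,\infty)\times(0,M)$.
\item[(S3)] \emph{Energy inequality.} The following holds for $t_1=0$ and for almost every $t_1>0$. For all $t_2>t_1$ and all smooth, nonnegative, nonincreasing $A$ on $[0,M]$,
\[
\int A\,e(t_2)\,d\mu+\frac12\int_{t_1}^{t_2}B_\eta(P)\,dt\le\int A\,e(t_1)\,d\mu,\qquad \eta=-A'.
\]
\end{enumerate}
By mollification, (S3) also holds when $\eta$ is only Lipschitz.

\subsection*{Main Theorem}
\begin{theorem}\label{main}
Let $n>0$, and let $u_0\in L^1\cap L^{n+1}$ be nonnegative with mass $M>0$. Put $N=\lfloor M/2\pi\rfloor$.
\begin{enumerate}
\item \emph{Existence.} Problem \eqref{eq} has a global solution.
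\end{enumerate}
Suppose also that $|x|^{1/2}u_0\in L^1$, and let $u$ be any solution. Then there are speeds $c_1\ge\dots\ge c_N>0$, continuous functions $x_j(t)$ with $x_j(t)/t\to c_j$, and a decomposition $u=u_1+\dots+u_N+r$ into nonnegative functions such that the following hold as $t\to\infty$.
\begin{enumerate}
\setcounter{enumi}{1}
\item \emph{Solitary waves.} For $1\le j\le N$,
\[
\norm{u_j(t)-\Phi_{c_j}(\cdot-x_j(t))}_{L^1\cap L^{n+1}}\to0 .
\]
\item \emph{Remainder.} The mass of $r(t)$ is $M-2\pi N$, and for every $\delta>0$
\[
\norm{r(t)}_{L^{n+1}}\to0,\qquad \int_{|x|>\delta t}r(t)\,dx\to0 .
\]
\item \emph{Bounds on the speeds.} With $\kappa=\int_0^{2\pi}\psi^\gamma$, $U_0=\int_x^\infty u_0$ and $1\le k\le N$,
\[
\kappa\sum_{j\le N}c_j^{\gamma}\le\int u_0^{n+1}dx,\qquad
\kappa\sum_{j\le k}c_j^{-\frac1{n+1}}\le\int_{\{U_0<2\pi k\}}(1-\cos U_0)\,dx<\infty .
\]
\end{enumerate}
\end{theorem}

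In particular,
\[
\Bigl\lVert u(t)-\sum_{j=1}^N\Phi_{c_j}(\cdot-x_j(t))\Bigr\rVert_{L^{n+1}(\R)}\to0,
\]
and the limit is taken along all times. Some comments on the scope of the theorem are in order.

Proposition \ref{euler} shows that sufficiently regular nonnegative solutions of \eqref{eq}, compactons included, are solutions in our sense. It also shows that our solutions satisfy \eqref{eq} in distributions wherever they stay away from zero.

Where $u$ reaches zero, (S1)--(S3) describe a free boundary problem that keeps $u$ nonnegative. The function $u^n$ may meet zero with nonzero slope at the rear edge. Energy is then lost, and \eqref{eq} does not hold in distributions across that edge. Some relaxation of this kind is unavoidable for nonnegative solutions. Indeed, if $M<2\pi$ the theorem forces $E(t)\to0$, whereas the regular solutions of Proposition \ref{euler} conserve $E$ and so cannot exist globally.

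We make no claim about solutions that change sign. For $n=1$ these include breathers, for which the conclusion is false. We do not prove uniqueness or the convergence of $x_j(t)-c_jt$, and the method does not cover $m\ne n+2$.

The paper is organized as follows. Section \ref{sec:est} contains the estimates on which the rest depends. In Section \ref{sec:reg} we solve a regularized problem and remove the regularization. In Section \ref{sec:dec} we obtain the decomposition with slowly varying speeds, and in Section \ref{sec:speed} we show that the speeds converge.

\subsection*{Notation}
We write $a\les b$ for $a\le Cb$, where $C$ depends only on $n$ and $u_0$. Unlabeled norms and integrals are in $\mu$. We set
\[
I_j=(2\pi(j-1),2\pi j),\quad m_j=2\pi j-\pi,\quad d(\mu)=\operatorname{dist}(\mu,2\pi\Z),\quad p_j(t)=P(t,2\pi j),
\]
and call the intervals $I_j$ cells. Note that $\psi\approx d^2$. We extend $P$ by zero outside $(0,M)$, so that $p_0=p_{N+1}=0$.

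\section{Main estimates}\label{sec:est}

\subsection{Relation to the original equation}
The next proposition justifies the definition. It is not used in the proof of Theorem \ref{main}.

\begin{proposition}\label{euler}
Let $v=\frac{n+1}nu^n$.
\begin{enumerate}
\item Suppose that $u\ge0$ solves \eqref{eq} in distributions, $u\in C([0,\infty);L^1)$ and $v\in L^\infty_{\rm loc}([0,\infty);H^2(\R))$. Then {\rm(S1)--(S3)} hold, with equality in {\rm(S3)}.
\item Suppose that {\rm(S1)--(S3)} hold and that $u\ge\delta>0$ on an open rectangle $\Omega$ in $(t,x)$. Then \eqref{eq} holds in distributions on $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $(u^{n+1})_x=uv_x$ and $|d\mu|=u\,dx$. Hence $P_\mu=-v_x\in L^2(d\mu)$, and (S1) follows. Also $U_t=uP+v_{xx}\in L^\infty_{\rm loc}L^2_x$. If $G'\in C_c^\infty(0,M)$, then
\[
\frac d{dt}\int G'X\,d\mu=\int G'(U)(uP+v_{xx})\,dx=\int(G'P-G''P_\mu)\,d\mu,
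\]
which is (S2).

By convexity, the increment of $u^{n+1}/n$ over $[t,t+s]$ lies between $v(t)\Delta u$ and $v(t+s)\Delta u$, where $\Delta u=-\partial_x\int_t^{t+s}U_t$. This justifies the chain rule
\[
\frac d{dt}\int A(U)\frac{u^{n+1}}n\,dx=\int\bigl(A(U)v_x-A'(U)P\bigr)(uP+v_{xx})\,dx .
\]
After integration by parts, the terms containing $uP$ give $-\frac12\int A'P^2d\mu$. Those containing $v_{xx}$ give $\int(\frac32A'P_\mu^2+A''PP_\mu)\,d\mu$. The sum is $-\frac12B_\eta(P)$.

(2) On the open set $\{(t,U(t,x)):(t,x)\in\Omega\}$ the function $X$ is continuous, and Lipschitz in $\mu$. Let $\zeta\in C_c^\infty(\Omega)$. Mollify (S2) in $\mu$, apply the chain rule to $\zeta(t,X)$, and remove the mollification. This gives
\[
\iint\bigl(\zeta_t+\zeta_xP+\zeta_{xx}\tau P_\mu\bigr)\,d\mu\,dt=0,
\]
with the derivatives of $\zeta$ evaluated at $(t,X)$. In the variable $x$ this reads $\iint(\zeta_tu+\zeta_xu^{n+2}-\zeta_{xx}v_x)\,dx\,dt=0$.
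\end{proof}

\subsection{Local smoothing}
\begin{lemma}\label{smooth}
Every solution satisfies $\int e(t)\le\int e(0)$ and
\[
\int_t^{t+1}\bigl(\norm{P_\mu}_2^2+\norm{P}_\infty^{2+\gamma}\bigr)\,ds\les1\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
The first claim is (S3) with $A=1$. Since $P$ vanishes at $\mu=0$,
\begin{equation}\label{GN}
\norm{P}_\infty^{1+\gamma/2}\les\int P^{\gamma/2}|P_\mu|\les\Bigl(\int e\Bigr)^{1/2}\norm{P_\mu}_2 .
\end{equation}
By Young's inequality, $\int P^2\le\norm{P_\mu}_2^2+C$. Now use (S3) with $A=2M-\mu$, for which $B_\eta(P)=3\norm{P_\mu}_2^2-\norm P_2^2$.
\end{proof}

Call a time $t$ \emph{regular} if it may be used as $t_1$ in (S3), if $P(t)\in H^1_0$ and the last assertion of (S1) holds at $t$, and if $\norm{P(t)}_\infty\le C_*$. By Lemma \ref{smooth} we can fix $C_*\les1$ so that regular times fill at least half of every unit interval.

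\subsection{The monotonicity formula}
Here, and in Sections \ref{sec:dec} and \ref{sec:speed}, we assume $|x|^{1/2}u_0\in L^1$. For $1\le j\le N$ define
\[
Q_j(t)=\int_{I_j}\psi\,d\tau(t),\qquad Z_j(t)=\frac1{2\pi}\int_{I_j}\psi X(t)\,d\mu .
\]
Then $Q_j(0)=\int_{\{U_0\in I_j\}}(1-\cos U_0)\,dx$. This is finite, because Minkowski's inequality gives
\[
\norm{U_0}_{L^2(0,\infty)}+\norm{M-U_0}_{L^2(-\infty,0)}\le\int|x|^{1/2}u_0\,dx .
\]

By (S2), for $w\in C_c^\infty(0,M)$ and all $s\le t$,
\begin{equation}\label{test}
\int w\,d\tau(t)-\int w\,d\tau(s)=\int_s^t\!\!\int(w'+w''')P .
\end{equation}
Fix a smooth nondecreasing function $\theta$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $0<H\le1$ put $\theta_H=\theta(d/H)$. Since $\psi'+\psi'''=0$,
\begin{equation}\label{cut}
|(\theta_H\psi)'+(\theta_H\psi)'''|\les H^{-1}\mathbf 1_{\{H/2\le d\le H\}} .
\end{equation}

\begin{lemma}\label{mono}
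For $1\le k\le N$ and $t\ge0$,
\begin{equation}\label{Qmono}
\sum_{j\le k}Q_j(t)+\int_0^tp_k\,ds=\sum_{j\le k}Q_j(0).
\end{equation}
For $1\le j\le N$ we have $Q_j\les1$ and $\int_t^{t+1}p_j^2\,ds\to0$ as $t\to\infty$. Moreover,
\begin{equation}\label{Z}
|X(t,\mu)-Z_j(t)|\les d(\mu)^{-2}\ \text{ on }I_j,\qquad Z_j(t)-Z_j(s)=\frac1{2\pi}\int_s^t\!\!\int_{I_j}P .
\end{equation}
\end{lemma}

\begin{proof}
Take $w=\theta_H\psi\mathbf 1_{I_j}$ in \eqref{test}. Since $\psi+\psi''=1$, the integral of $w'+w'''$ is $1$ over the left half of $I_j$ and $-1$ over the right half. Let $H\to0$. Using monotone convergence on the left of \eqref{test}, and \eqref{cut} with dominated convergence on the right, we get
\[
Q_j(t)-Q_j(0)=\int_0^t(p_{j-1}-p_j)\,ds .
\]
Summing over $j$ gives \eqref{Qmono}. As $P\ge0$, it follows that $Q_j\les1$ and $p_j\in L^1(0,\infty)$. Interpolation with the $L^{2+\gamma}$ bound of Lemma \ref{smooth} gives $\int_t^{t+1}p_j^2\to0$.

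On $I_j$ we have $|X(t,\mu)-X(t,m_j)|\le Q_j/\psi(\mu)$, which gives the first part of \eqref{Z}. For the second, test (S2) with the same $w$ and note that $w+w''\to1$ boundedly on $I_j$.
\end{proof}

\subsection{Two lower bounds for the smoothing form}
For small $h>0$ define the periodic Lipschitz weight $\eta_h$ and the quantity $D_h$ by
\[
\eta_h=\frac{h}{\max(\psi,\psi(h))},\qquad
D_h=\int_{\{d\ge h\}}\psi\,g_\mu^2\,d\mu,\qquad g=\frac P\psi .
\]
By the Cauchy--Schwarz inequality and $\int_a^\pi\psi^{-1}=\cot(a/2)\le2/a$,
\begin{equation}\label{CS}
|g(\mu)-g(m_j)|^2\le\frac{2D_h}{d(\mu)}\qquad\text{for }\mu\in I_j,\ d(\mu)\ge h .
\end{equation}

\begin{lemma}\label{square}
For all small $h$ and all $P\in H^1_0(0,M)$,
\[
B_{\eta_h}(P)\ge hD_h-Ch^2\norm P_\infty^2-Ch^{-2}\sum_{j=1}^Np_j^2 .
\]
\end{lemma}

\begin{proof}
We estimate the contribution to $h^{-1}B_{\eta_h}$ of each half of each of the cells $I_1,\dots,I_{N+1}$. By periodicity and reflection it suffices to treat $(0,\pi)$, with an arbitrary boundary value $p=P(0)$. Let $D=\int_h^\pi\psi g_\mu^2$.

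Since $\psi'^2/\psi-\psi=2\psi''$, substituting $P=\psi g$ gives
\[
\frac{3P_\mu^2}{\psi}-\frac{2\psi'PP_\mu}{\psi^2}-\frac{P^2}\psi=3\psi g_\mu^2+2(\psi'g^2)_\mu .
\]
So $(h,\pi)$ contributes $3D-2\psi'(h)g(h)^2\ge3D-2hg(h)^2$.

On $(0,h)$ we use
\[
\int_0^hP^2\le2hp^2+h^2\int_0^hP_\mu^2,\qquad
h\int_0^hP_\mu^2\ge(P(h)-p)^2\ge\tfrac9{10}P(h)^2-9p^2 .
\]
As $\psi(h)=\frac12h^2+O(h^4)$ and $\frac{27}{20}>\frac43$, this interval contributes
\[
\frac1{\psi(h)}\int_0^h(3P_\mu^2-P^2)\ge\tfrac43hg(h)^2-Ch^{-3}p^2 .
\]
Finally $|g(h)-g(\pi)|^2\le2D/h$, so $g(h)^2\le3D/h+3g(\pi)^2$. The half cell therefore contributes at least $D-2hg(\pi)^2-Ch^{-3}p^2$. Sum over the half cells and multiply by $h$.
\end{proof}

The second bound says that little energy can move forward past a point where $P$ nearly vanishes. Fix $\beta=23/8$.

\begin{lemma}\label{hardy}
There is $\varrho\in(0,1)$ with the following property. Let $0<h<1$, let $J=[\mu_0-\varrho h,\mu_0+\varrho h]\subset(0,M)$, and let $\eta=h^{\beta-1}(h+|\mu-\mu_0|)^{-\beta}$. Then for nonnegative $P\in H^1_0(0,M)$,
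\[
B_\eta(P)\ge h^{-2}\bigl(\max_JP\bigr)^2-Ch^{-2}\bigl(\min_JP\bigr)^2-Ch^{\beta-1}\norm P_\infty^2 .
\]
\end{lemma}

\begin{proof}
All integrals are over $\R$. Put $\rho=h+|\mu-\mu_0|$ and $p=P(\mu_0)$. The Dirac mass in $\eta''$ is negative, so
\[
2\int\eta'PP_\mu\ge-\beta(\beta+1)\int\eta\rho^{-2}P^2 .
\]
Hardy's inequality on each side of $\mu_0$ gives
\[
\int\eta P_\mu^2\ge\frac{(\beta+1)^2}4\int\eta\rho^{-2}(P-p)^2 .
\]
Since $\beta<3$, we have $\beta(\beta+1)<\frac34(\beta+1)^2$. Also $\int\eta\rho^{-2}\les h^{-2}$, and $\eta\le\delta\eta\rho^{-2}+C_\delta h^{\beta-1}$ for any $\delta>0$. Hence, with constants $\kappa_1,C_1>0$ that do not depend on $\varrho$,
\[
B_\eta(P)\ge\kappa_1\int\eta P_\mu^2-C_1h^{-2}p^2-C_1h^{\beta-1}\norm P_\infty^2 .
\]
On $J$ we have $\eta\ge1/(8h)$, so
\[
p^2\le\bigl(\max_JP\bigr)^2\le2\bigl(\min_JP\bigr)^2+32\varrho h^2\int\eta P_\mu^2 .
\]
Choose $\varrho<1$ with $\kappa_1/(32\varrho)\ge C_1+1$.
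\end{proof}

\section{The regularized problem}\label{sec:reg}

\subsection{A particle system}
We regularize \eqref{lag} by an upwind discretization in $\mu$, whose numerical viscosity preserves local smoothing. The same device is used for KdV in \cite{HKR}.

Let $\ep=M/K$ with $K$ a large integer. The unknowns are $X_1>\dots>X_K$, with $X_k(0)=X_0((k-\frac12)\ep)$. For $1\le k\le K-1$ put
\[
\tau_k=\frac{X_k-X_{k+1}}\ep,\qquad P_k=\tau_k^{-n-1},\qquad e_k=\frac1n\tau_k^{-n},
\]
and put $P_k=e_k=0$ for all other $k\in\Z$. With $q_k=(P_{k+1}-P_k)/\ep$, the system is
\begin{equation}\label{ode}
\dot X_k=\frac{P_k+P_{k-1}}2+\frac{q_{k-1}-q_{k-2}}\ep,\qquad1\le k\le K .
\end{equation}

\begin{lemma}\label{disc}
Let $A$ be smooth, positive and nonincreasing near $[0,M]$. Put $A_k=A(k\ep)$ and $\eta_k=(A_k-A_{k+1})/\ep$. For small $\ep$, solutions of \eqref{ode} satisfy
\[
\frac d{dt}\sum_kA_ke_k\le-\frac12\sum_k\Bigl(3\eta_{k+1}q_k^2+2\,\frac{\eta_{k+1}-\eta_k}\ep P_kq_k-\eta_kP_kP_{k+1}\Bigr).
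\]
\end{lemma}

\begin{proof}
Let $r_k=q_k-q_{k-1}$. Since $\dot e_k=-P_k\dot\tau_k$,
\[
\ep\dot e_k=\tfrac12P_k(P_{k+1}-P_{k-1})+\ep^{-1}P_k(r_k-r_{k-1})\qquad\text{for all }k\in\Z .
\]
Multiply by $A_k$ and sum by parts. The first term gives $\frac\ep2\sum\eta_kP_kP_{k+1}$. The second gives $-\sum A_{k+1}q_kr_k+\sum\eta_kP_kr_k$. From $q_kr_k\ge\frac12(q_k^2-q_{k-1}^2)$ we get
\[
-\sum A_{k+1}q_kr_k\le-\frac\ep2\sum\eta_{k+1}q_k^2 .
\]
One more summation by parts gives
\[
\sum\eta_kP_kr_k=-\sum\bigl(\ep\eta_{k+1}q_k^2+(\eta_{k+1}-\eta_k)P_kq_k\bigr).
\]
Add the three contributions and divide by $\ep$.
\end{proof}

By Jensen's inequality $\ep\sum e_k(0)\le\int e(0)$, and by Lemma \ref{disc} with $A=1$ this bound persists. So the $\tau_k$ stay away from zero, and \eqref{ode} has a global solution.

Let $P^\ep$ and $X^\ep$ be the piecewise linear functions with $P^\ep(k\ep)=P_k$ and $X^\ep((k-\frac12)\ep)=X_k$. Then $P^\ep\in H^1_0(0,M)$ and $\int(P^\ep)^\gamma\les1$. Using \eqref{GN} and $A=2M-\mu$ as in Lemma \ref{smooth}, we find, uniformly in $\ep$ and $t$,
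\begin{equation}\label{unif}
\int_t^{t+1}\bigl(\norm{P^\ep_\mu}_2^2+\norm{P^\ep}_\infty^{2+\gamma}\bigr)\,ds\les1 .
\end{equation}

\subsection{Removing the regularization}
\begin{proof}[Proof of Theorem \ref{main}(1)]
For $w\in C_c^\infty(0,M)$, summation by parts in \eqref{ode} gives
\begin{equation}\label{cons}
\frac d{dt}\,\ep\sum_kw\bigl((k-\tfrac12)\ep\bigr)X_k=\int(w+w'')P^\ep+O_w(\ep\norm{P^\ep}_\infty).
\end{equation}
By \eqref{unif}, these averages are bounded and equicontinuous on bounded time intervals. Since $X^\ep$ is monotone in $\mu$, it is locally bounded. By the theorems of Helly and Arzel\`a--Ascoli, along a sequence $\ep\to0$ we have $X^\ep\to X$ in $L^1_{\rm loc}(0,M)$, locally uniformly in $t$. The limit is nonincreasing and $X(0)=X_0$. Define $\tau$, $P$ and $e$ from $X$.

We show that $P^\ep\to P$ strongly. Fix $t$, and suppose that along a subsequence $P^\ep(t)$ is bounded in $H^1_0$ and converges uniformly to some $P_*$. Then $-X^\ep_\mu(t)\to P_*^{-1/(n+1)}$ locally uniformly on $\{P_*>0\}$, so $\tau(t)=P_*^{-1/(n+1)}d\mu$ on that set. By Fatou's lemma $P_*^{-1/(n+1)}$ is locally integrable in $(0,M)$, so $P_*>0$ almost everywhere. Therefore $P_*=P(t)$, whatever the subsequence.

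By \eqref{unif} and Fatou's lemma, such a subsequence exists for almost every $t$. This gives the last assertion of (S1). The argument also shows that, for each $\Lambda$,
\[
\mathbf 1_{\{\norm{P^\ep(t)}_{H^1}\le\Lambda\}}\norm{P^\ep(t)-P(t)}_\infty\to0\qquad\text{for almost every }t .
\]
The times in a unit interval at which $\norm{P^\ep}_{H^1}>\Lambda$ have measure $O(\Lambda^{-2})$. So $\norm{P^\ep-P}_\infty\to0$ locally in measure. By \eqref{unif} this also holds in $L^2_{\rm loc}$, and $P^\ep\rightharpoonup P$ in $L^2_{\rm loc}H^1_0$. Passing to a subsequence, $P^\ep(t)\to P(t)$ uniformly for almost every $t$. This proves (S1), and (S2) follows from \eqref{cons}.

For (S3), we may replace $A$ by $A+\delta(2M-\mu)$ and let $\delta\to0$ at the end. So we may assume that Lemma \ref{disc} applies. Integrate that inequality over $[t_1,t_2]$ and multiply by $\ep$. The term with $q_k^2$ is weakly lower semicontinuous, and the other two terms converge. At $t_1$ we use Jensen's inequality if $t_1=0$, and the uniform convergence of $P^\ep(t_1)$ otherwise. At $t_2$ we use the lower semicontinuity of $\tau\mapsto\int A(\tac)^{-n}$ under weak convergence of measures. It holds because $\sigma\mapsto\sigma^{-n}$ is convex, nonnegative and tends to zero at infinity \cite{GS}.
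\end{proof}

\section{Decomposition into solitary waves}\label{sec:dec}

From now on $X$ is any solution. For $\bb\in(0,\infty)^N$ let $P_\bb=b_j\psi$ on $I_j$, $j\le N$, and $P_\bb=0$ on $(2\pi N,M)$. Put $e_\bb=P_\bb^\gamma/n$ and $\tau_\bb=P_\bb^{-1/(n+1)}d\mu$. We write $|\cdot|$ for the total variation of a measure.

\begin{proposition}\label{close}
There are $0<c_-<c_+$ with the following property. Given $\delta,R>0$, for every sufficiently large $t$ there is $\bb\in[c_-,c_+]^N$ such that, for all $t'\in[t,t+R]$,
\[
\norm{e(t')-e_\bb}_{L^1(0,M)}+|\tau(t')-\tau_\bb|\bigl(\{0<\mu<2\pi N:\ d\ge\delta\}\bigr)\le\delta .
\]
\end{proposition}

\begin{proof}
Let $K$ be a large integer with $2^K\ge R$. Implicit constants do not depend on $K$, $R$ or $t$. We write $o(1)$ for a quantity that tends to zero as $t\to\infty$ with $K$ fixed.

\emph{Step 1. A window with little dissipation.} Let $A_h(\mu)=\int_\mu^{2\pi(N+1)}\eta_h$. The integral of $\eta_h$ over a half cell is $4+O(h^2)$. So $A_h$ is bounded, and $|A_h-A_0|\les h/(h+d)$, where $A_0=4+8(N+1-j)$ on $I_j$. In particular $\norm{A_h-A_0}_1\les h^{1/2}$.

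For $K\le k\le2K$ pick a regular time $s_k\in[t-2^k-1,t-2^k]$. Since $0\le\int A_0e\les1$, a telescoping sum provides $k\in[K,2K-1]$ with
\[
\int A_0e(s_{k+1})-\int A_0e(s_k)\les K^{-1}.
\]
Set $T=2^k$ and $h=(KT)^{-1/2}$. Apply (S3) with $A=A_h$ on $[s_{k+1},s_k]$, and use Lemmas \ref{smooth}, \ref{mono} and \ref{square}. As $e$ is bounded at regular times,
\[
h\int_{s_{k+1}}^{s_k}D_h\,dt\les K^{-1}+h^{1/2}+h^2T+o(1)\les K^{-1}=h^2T .
\]
Hence there is a regular time $s\in[s_{k+1},s_k]$ with $D_h(s)\les h$.

\emph{Step 2. The profile at time $s$.} Let $H=K^{1/4}h$, and $b_j=g(s,m_j)$ for $1\le j\le N+1$. Then $b_j\les1$, and \eqref{CS} gives
\begin{equation}\label{prof}
P(s)=\bigl(b_j+O(K^{-1/8})\bigr)\psi\qquad\text{on }I_j\cap\{d\ge H/2\}.
\end{equation}
The function $P$ vanishes on $(M,2\pi(N+1))$, so $b_{N+1}\les K^{-1/8}$. For $j\le N$,
\[
1\gtrsim Q_j(s)\gtrsim(b_j+K^{-1/8})^{-\frac1{n+1}} .
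\]
Thus, for large $K$, the vector $\bb=(b_1,\dots,b_N)$ lies in a fixed cube $[c_-,c_+]^N$. By (S1), $\tau(s)=P(s)^{-1/(n+1)}d\mu$ on $(0,2\pi N)\cap\{d\ge H/2\}$.

Let $\Pi=\theta_HP_\bb$, which belongs to $C_c^\infty(0,M)$, and define
\[
\mathcal H(t')=\int e(t')+\int\Pi\,d\tau(t')-\Bigl(1+\frac1n\Bigr)\int\Pi^\gamma .
\]
By \eqref{prof} and the boundedness of $P(s)$, we have $|\mathcal H(s)|\les K^{-\gamma/8}$.

\emph{Step 3. Propagation to $[s,t+R]$.} This interval has length $O(T)$, and $H^2T=K^{-1/2}$. Use (S3) and Lemma \ref{square} with $H/2$ in place of $h$. This gives
\[
H\int_s^{t+R}D_{H/2}\,dt'\les1+H^2T+o(1)\les1 .
\]
By \eqref{CS}, on $\{H/2\le d\le H\}$ we have $P\les H^2\norm P_\infty+H^{3/2}D_{H/2}^{1/2}$. So \eqref{test} and \eqref{cut} yield, for $s\le t'\le t+R$,
\[
\Bigl|\int\Pi\,d\tau(t')-\int\Pi\,d\tau(s)\Bigr|\les H^2T+HT^{1/2}\les K^{-1/4}.
\]
Since $s$ is regular, $\int e(t')\le\int e(s)$. Therefore $\mathcal H(t')\les K^{-\gamma/8}$ for every such $t'$.

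\emph{Step 4. Coercivity.} We have $\mathcal H=\int\omega(\tac,\Pi)\,d\mu+\int\Pi\,d\tau^{\rm sing}$, where $\tau^{\rm sing}$ is the singular part of $\tau$ and
\[
\omega(\sigma,\Pi)=\frac1n\sigma^{-n}+\Pi\sigma-\Bigl(1+\frac1n\Bigr)\Pi^\gamma .
\]
If $\Pi>0$ and $\sigma=\Pi^{-1/(n+1)}y$, then $\omega=\Pi^\gamma(\frac1ny^{-n}+y-1-\frac1n)$. The last factor is positive for $y\ne1$, and is comparable to $y^{-n}+y$ near $0$ and $\infty$. Hence for every $\delta'>0$,
\[
|\sigma^{-n}-\Pi^\gamma|+|\Pi\sigma-\Pi^\gamma|\le\delta'\Pi^\gamma+C_{\delta'}\,\omega(\sigma,\Pi).
\]
This also holds when $\Pi=0$. Integrating,
\[
\norm{e(t')-\Pi^\gamma/n}_1+|\Pi\tau(t')-\Pi^\gamma d\mu|\bigl((0,M)\bigr)\les\delta'+C_{\delta'}K^{-\gamma/8}.
\]
Now $\Pi=P_\bb$ on $\{d\ge H\}$, and $P_\bb\gtrsim\delta^2$ on $(0,2\pi N)\cap\{d\ge\delta\}$. Choose $\delta'$ small, then $K$ large, then $t$ large.
\end{proof}

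Define the continuous functions
\[
c_j(t)=Z_j(t+1)-Z_j(t)=\frac1{2\pi}\int_t^{t+1}\!\!\int_{I_j}P,\qquad \mathbf c(t)=(c_1(t),\dots,c_N(t)).
\]

\begin{corollary}\label{slow}
For large $t$ we have $c_j(t)\in[c_-/2,2c_+]$. As $t\to\infty$, for every $R>0$ and every compact set $F\subset I_1\cup\dots\cup I_N$, the quantities
\[
\sup_{0\le s\le R}|\mathbf c(t+s)-\mathbf c(t)|,\qquad\norm{e(t)-e_{\mathbf c(t)}}_1,\qquad|\tau(t)-\tau_{\mathbf c(t)}|(F),\qquad\int_t^{t+1}\!\!\int_{2\pi N}^MP
\]
tend to zero.
\end{corollary}

\begin{proof}
Apply Proposition \ref{close} with $R+1$ in place of $R$. On each unit time interval in $[t,t+R+1]$, the function $P^\gamma-P_\bb^\gamma$ is small in $L^1_{t,\mu}$, and $P$ is bounded in $L^2_{t,\mu}$. Hence $P-P_\bb$ is small in $L^1_{t,\mu}$. Since $\int_{I_j}\psi=2\pi$, the vector $\mathbf c(t+s)$ is close to $\bb$ for $0\le s\le R$. All the claims follow.
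\end{proof}

\section{Convergence of the speeds}\label{sec:speed}

Corollary \ref{slow} still allows the waves to exchange energy slowly. We first show that almost no energy moves forward across a wide gap. Let
\[
S_j(t)=\int_0^{2\pi j}e(t)\,d\mu
\]
be the energy of the first $j$ cells.

\subsection{Energy flux across a gap}
\begin{lemma}\label{gap}
Let $1\le j<N$ and let $L$ be large. Suppose that $t_1,t_2$ are regular times with $t_1\le t_2\le t_1+L^{2/3}$, and that $Z_j(t_1)-Z_{j+1}(t_1)\ge L$. Then
\[
S_j(t_2)\le S_j(t_1)+CL^{\frac23-\frac{15}{14}} .
\]
\end{lemma}

\begin{proof}
By \eqref{Z}, there is $a\approx L^{-1/2}$ such that $[2\pi j-a,2\pi j+a]$ has $\tau(t_1)$-measure at least $L/2$. Put $h=L^{-4/7}$, and cover this interval by $O(a/h)$ intervals of length $\varrho h$. One of them, with center $\mu_0$, has measure $\gtrsim Lh/a\approx L^{13/14}$.

Let $J$ and $\eta$ be as in Lemma \ref{hardy}. Take a cutoff $0\le w\le1$ that equals $1$ on the chosen interval, is supported in $J$, and satisfies $|w'|+|w'''|\les h^{-3}$. The function $\ell(t)=\int w\,d\tau(t)$ is continuous, and $\ell(t_1)\gtrsim L^{13/14}$.

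Suppose that $\ell\ge\ell(t_1)/2$ on $[t_1,t]$, for some $t\le t_2$. By (S1), at almost every time in this interval,
\[
\min_JP\le(|J|/\ell)^{n+1}\les L^{-3/2}\le h^2 .
\]
Let $A(\mu)=\int_\mu^\infty\eta\big/\int_\R\eta$, and note that $\int_\R\eta=2/(\beta-1)$. By (S3) and Lemmas \ref{smooth} and \ref{hardy}, for some $\kappa_2>0$,
\begin{equation}\label{flux}
\int Ae(t)+\kappa_2h^{-2}\int_{t_1}^t\bigl(\max_JP\bigr)^2\le\int Ae(t_1)+Ch^{\beta-1}L^{2/3}.
\end{equation}
Here $h^{\beta-1}=L^{-15/14}$, so the right side is $O(1)$. By \eqref{test} and the Cauchy--Schwarz inequality,
\[
|\ell(t)-\ell(t_1)|\les h^{-2}\int_{t_1}^t\max_JP\les h^{-1}L^{1/3}=L^{19/21}.
\]
Since $\frac{19}{21}<\frac{13}{14}$, this is less than $\ell(t_1)/4$ for large $L$. By continuity, the assumption on $\ell$ holds up to $t_2$, and so does \eqref{flux}.

Finally, $\beta>2$ gives $\norm{A-\mathbf 1_{(0,2\pi j)}}_1\les a+h\les L^{-1/2}$. At the regular times $t_1$ and $t_2$ the function $e$ is bounded. So replacing $\int Ae$ by $S_j$ costs $O(L^{-1/2})$, which is smaller than the stated error.
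\end{proof}

Define the continuous functions
\[
\sigma_0=0,\qquad \sigma_j(t)=\frac\kappa n\sum_{i\le j}c_i(t)^\gamma .
\]
By Corollary \ref{slow}, $S_j-\sigma_j\to0$, and the oscillation of $\sigma_j$ over $[t,t+R]$ tends to zero for each $R$.

\begin{lemma}\label{order}
Let $1\le j<N$ and $\ep,\delta>0$. There is $t_*$ such that, if $t_*\le t_1\le t_2$ and $|c_j-c_{j+1}|\ge\ep$ on $[t_1,t_2]$, then $\sigma_j(t_2)\le\sigma_j(t_1)+\delta$.
\end{lemma}

\begin{proof}
The gap $\Gamma=Z_j-Z_{j+1}$ is nonnegative, and $\Gamma(t+1)-\Gamma(t)=c_j(t)-c_{j+1}(t)$ has constant sign on $[t_1,t_2]$. Summing forward from $t_1$ if the sign is positive, and backward from $t_2$ if it is negative, we get
\[
\Gamma(t)\ge\ep(\rho(t)-1),\qquad \rho(t)=\min(t-t_1,t_2-t).
\]

Let $R$ be large, depending on $\ep$ and $\delta$. If $t_2-t_1\le4R$, the claim follows from the slow variation of $\sigma_j$. Otherwise choose regular times $s_0<s_1<\cdots$ with $s_0\in[t_1+R,t_1+R+1]$ and
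\[
\tfrac12L_i^{2/3}\le s_{i+1}-s_i\le L_i^{2/3},\qquad L_i=\tfrac12\ep\rho(s_i)\le\Gamma(s_i).
\]
Stop at the first index $k$ with $s_k\ge t_2-R$. For large $R$ each step is at most $\rho(s_i)/2$. Hence $s_k\le t_2$, and $\rho\approx\rho(s_i)\ge R$ on $[s_i,s_{i+1}]$. By Lemma \ref{gap},
\[
S_j(s_k)-S_j(s_0)\les\sum_{i<k}(s_{i+1}-s_i)L_i^{-15/14}\le C_\ep\int_{R/2}^\infty y^{-15/14}\,dy .
\]
This is at most $\delta/2$ when $R$ is large. Now take $t_*$ so large that replacing $S_j(s_0)$ and $S_j(s_k)$ by $\sigma_j(t_1)$ and $\sigma_j(t_2)$ costs at most $\delta/2$.
\end{proof}

\subsection{A maximum principle}
\begin{proposition}\label{conv}
Each $c_j(t)$ has a positive limit as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $\sigma_j^+$ and $\sigma_j^-$ be the upper and lower limits of $\sigma_j$, and let $o_j=\sigma_j^+-\sigma_j^-$. Clearly $o_0=0$. The total energy is nonincreasing along regular times and equals $\sigma_N+o(1)$. Since $\sigma_N$ varies slowly, $o_N=0$.

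Suppose that $1\le j<N$ and $o_j>0$. Take $\sigma_j^-<\alpha<\alpha'<\sigma_j^+$ and $\ep>0$. There are arbitrarily late intervals on which $\sigma_j$ goes from $\alpha$ to $\alpha'$ while staying in $[\alpha,\alpha']$. By Lemma \ref{order}, every sufficiently late one contains a time at which $|c_j-c_{j+1}|<\ep$. At that time
\[
2\sigma_j=\sigma_{j-1}+\sigma_{j+1}+O(\ep).
\]
Letting $\ep\to0$, we obtain
\[
2\alpha\le\sigma_{j-1}^++\sigma_{j+1}^+,\qquad 2\alpha'\ge\sigma_{j-1}^-+\sigma_{j+1}^- .
\]
Let $\alpha\to\sigma_j^+$ in the first inequality and $\alpha'\to\sigma_j^-$ in the second. This gives $2o_j\le o_{j-1}+o_{j+1}$.

If $\max_j o_j$ were positive, this inequality would fail at the smallest index attaining the maximum. So every $\sigma_j$ converges, and hence so does every $c_j$. The limits are at least $c_-/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)--(4)}
Let $c_j=\lim c_j(t)$ and $x_j=Z_j$. By \eqref{Z}, $x_j(t)/t\to c_j$. Since $Z_j\ge Z_{j+1}$, the speeds are ordered. Let $u_j(t)$ and $r(t)$ be the densities of the images under $X(t,\cdot)$ of Lebesgue measure on $I_j$ and on $(2\pi N,M)$. Their sum is $u(t)$, and they live on intervals with disjoint interiors.

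By Corollary \ref{slow} and Proposition \ref{conv},
\[
X(t,\mu)-X(t,m_j)\to X_{c_j}\bigl(\mu-2\pi(j-1)\bigr)\qquad\text{for }\mu\in I_j .
\]
The left side is bounded by $Q_j/\psi$, and the right side is odd about $m_j$. So $Z_j(t)-X(t,m_j)\to0$ by dominated convergence. It follows from \eqref{wave} that $u_j(t,\cdot+x_j(t))\to\Phi_{c_j}$ weakly as measures. In addition,
\[
\int u_j(t)^{n+1}dx=n\int_{I_j}e(t)\to\kappa c_j^\gamma=\int\Phi_{c_j}^{n+1}dx .
\]
By uniform convexity the convergence is strong in $L^{n+1}$. Both functions are nonnegative with mass $2\pi$, so it is also strong in $L^1$. This proves (2).

Next, $\int r(t)^{n+1}dx=n\int_{2\pi N}^Me(t)\to0$. For $w\in C_c^\infty(2\pi N,M)$, (S2) and Corollary \ref{slow} give $t^{-1}\int wX(t)\to0$. As $X$ is monotone, $X(t,\mu)/t\to0$ for every $\mu\in(2\pi N,M)$. This proves (3).

The first bound in (4) follows from $\int e(t)\le\int e(0)$. For the second, Corollary \ref{slow} gives
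\[
\liminf_{t\to\infty}Q_j(t)\ge\int_{I_j}\psi\,(c_j\psi)^{-\frac1{n+1}}=\kappa\,c_j^{-\frac1{n+1}},
\]
and we apply \eqref{Qmono}. \qed

\end{document}
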